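\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}[defin]{Lemma}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{example}[defin]{Example}
\newtheorem{remark}[defin]{Remark}
\newtheorem{notation}[defin]{Notation}
\newtheorem{fact}[defin]{Fact}
\newtheorem{hyp}[defin]{Hypothesis}

\newcommand{\ck}{\mathcal{K}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{The main gap for locally presentable categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in ZFC, a main gap theorem for all locally presentable categories. Either such a category has $2^\lambda$ objects of size $\lambda$ for every sufficiently closed regular $\lambda$, or each of its objects is the colimit of a well-founded tree of small objects and pure monomorphisms, with a uniform bound on the rank of the tree. In the second case there is an ordinal $\gamma$ such that at most $\beth_\gamma(|\alpha|+\aleph_0)$ objects have size $\aleph_\alpha$. The category need not be finitary, and no exactness of colimits is assumed. The proof replaces nonforking by disjointness in a modular lattice of corelations.
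\end{abstract}

\maketitle

\section{Introduction}

Forking was invented in order to count models. Shelah's main gap theorem \cite{shelahbook} divides the complete countable first-order theories into two kinds. Those of the first kind have $2^\lambda$ models in every uncountable cardinal $\lambda$. For those of the second kind, every model is determined by a well-founded independent tree of small submodels, and there are at most $\beth_{\omega_1}(|\alpha|+\aleph_0)$ models of size $\aleph_\alpha$. Recovering this dichotomy is a standard test for any extension of stability theory; see \cite[\S4]{sh702}.

Lieberman, Rosick\'y and Vasey formulated stable independence for abstract categories in \cite{lrv19}. In \cite[3.1]{lrv23} they showed, under coherence and continuity hypotheses, that a cellular category has a stable independence notion exactly when its cellular morphisms are generated by a set. Cox, Kamsma and Rosick\'y \cite{ckr} have since studied cellular generation in arbitrary locally presentable categories. On this view, stability says that objects are cell complexes with small cells. That is still far from a classification, because a cell may be attached across many earlier cells. For instance, pure monomorphisms of modules are cofibrantly generated over every ring \cite{lprv}, although most module categories are unclassifiable. A classification requires that each cell be attached to a \emph{single} earlier cell, so that the complex is a tree.

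Our main result (Theorem \ref{main}) is that in \emph{every} locally presentable category this can be arranged, unless the number of objects is maximal. More precisely, one of the following holds. The first possibility is that, for some $\nu$, there are $2^\lambda$ objects of size $\lambda$ whenever $\lambda$ is regular and $\kappa^\nu<\lambda$ for all $\kappa<\lambda$. The second is that every object is the colimit of a tree of small objects and pure monomorphisms, of bounded rank. The number of objects of size $\aleph_\alpha$ is then at most $\beth_\gamma(|\alpha|+\aleph_0)$, for a fixed $\gamma$. The theorem covers varieties and quasivarieties in signatures of any cardinality, algebras with infinitary operations of bounded arity, Grothendieck toposes and Grothendieck abelian categories.

A locally finitely presentable category with a countable presentation is an elementary class in a countable language, so Shelah's theorem applies to it. For countable Horn theories and varieties, finer results are due to Palyutin and Starchenko \cite{ps} and to Hart, Starchenko and Valeriote \cite{hsv}. Beyond first-order logic, main gap theorems are known for excellent classes \cite{gh}, and for sufficiently saturated models in homogeneous model theory \cite{hs,gl}. These results rest on finite tuples, regular types and prime models, none of which is available here. In general the objects of a locally presentable category do not form an abstract elementary class, so the recent preprint on eventual categoricity \cite{openai} also concerns a different setting. We know of no earlier dichotomy for the whole class.

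The proof uses no model theory. To an object $N$ we attach the lattice $L(N)$ of its reflexive corelations. If there are not many objects, this lattice is modular and upper continuous (Section \ref{corel-sec}), and disjointness in it is the independence relation given by the cellular squares of \cite{lrv23}. The main step is that independent joins of closed elements are direct summands (Section \ref{summand-sec}). This does the work of both NDOP and NOTOP. Trees, and a lattice-theoretic notion of depth, occupy Section \ref{tree-sec}. An appendix proves the criterion for many objects that is used for the order property.

Several ingredients are borrowed. Difunctionality is the defining property of Mal'cev categories \cite{clp}, and corresponds to normality of primitive formulas in Palyutin's work on Horn classes. For modules, $L(N)$ is essentially a lattice of pp-imaginaries \cite{prest}, and the summand property is modelled on quasi-continuous modules \cite{mm}. Ladder systems, and the argument with two coinitialities in the appendix, are standard tools of Eklof and Shelah \cite{em,shelahbook}.

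The theorem is weaker than Shelah's in two respects. The lower bound is obtained for the proper class of cardinals described above, not for all large cardinals. The ordinal $\gamma$ is not computed.

For locally presentable categories and purity we follow \cite{ar}, and for modular lattices \cite[Ch.~III]{stenstrom}.

\section{Corelations}\label{corel-sec}

Throughout, $\ck$ is a locally $\mu$-presentable category and \emph{pure} means $\mu$-pure. We fix a cardinal $\nu_0\ge\mu$ bounding the number of morphisms in a skeleton $\ck_\mu$ of the $\mu$-presentable objects. Wide pushouts under $P$ are written $\coprod_P$.

\begin{defin}
A regular cardinal $\lambda$ is \emph{$\nu$-closed} if $\kappa^\nu<\lambda$ for all $\kappa<\lambda$; an example is $(2^\chi)^+$ for $\chi\ge\nu$. As in \cite{br}, an object has \emph{size} $\lambda$ if its presentability rank is $\lambda^+$. Let $I(\lambda,\ck)$ be the number of isomorphism classes of such objects. We say that $\ck$ has \emph{many objects} if there is an infinite $\nu$ such that $I(\lambda,\ck)=2^\lambda$ for every $\nu$-closed $\lambda$.
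\end{defin}

\begin{fact}[{\cite[\S2.D]{ar}}]\label{pure} \
\begin{enumerate}
\item A morphism $P\to N$ is pure if and only if it is a $\mu$-directed colimit, under $P$, of split monomorphisms. These can be taken to be pushouts of morphisms of $\ck_\mu$.
\item Pure morphisms are regular monomorphisms. They are closed under composition, pushouts and $\mu$-directed colimits. If $gf$ is pure, so is $f$.
\item Let $\lambda$ be $\nu_0$-closed. An object is $\lambda$-presentable if and only if it receives fewer than $\lambda$ morphisms from $\ck_\mu$. Every morphism with $\lambda$-presentable domain factors through a $\lambda$-presentable pure subobject.
\end{enumerate}
\end{fact}

By (1), if $M_i\to N_i$ are pure morphisms under $P$, then $\coprod_PM_i\to\coprod_PN_i$ is pure. In particular, any set of pure extensions of an object embeds in a single pure extension. We use this without mention, and we omit pure inclusions from the notation.

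\begin{defin}
A \emph{corelation} $X$ on $N$ is a pair $u,v:N\to Z$ with a common retraction. A \emph{witness} for $f,g:N\to W$ is a morphism $h:Z\to W$ with $hu=f$ and $hv=g$. We write $f\sim_Xg$, and say that $f$ and $g$ \emph{agree on $X$}, if there is a witness in some pure extension of $W$. Put $X\le Y$ if $f\sim_Yg$ always implies $f\sim_Xg$. Let $L(N)$ be the resulting poset.
\end{defin}

A morphism $f:M\to N$ induces $f_*:L(M)\to L(N)$ by pushout, and $g\sim_{f_*X}g'$ if and only if $gf\sim_Xg'f$. For $a:A\to N$, let $[a]$ be its cokernel pair, so that $f\sim_{[a]}g$ means $fa=ga$. When the morphism is understood, we write $A$ for $[a]$.

\begin{remark}\label{basic}
Joins in $L(N)$ are wide pushouts under $N\sqcup N$. They correspond to intersections of relations, and $f_*$ preserves them. The top element $1=[\id]$ is the join of the $[a]$ with $A\in\ck_\mu$.

Call a corelation \emph{basic} if $N\sqcup N\to Z$ is a pushout of a morphism of $\ck_\mu$. For such a corelation, pure extensions are not needed to find witnesses, and it lies below some $[a]$ with $A\in\ck_\mu$. Any morphism $N\sqcup N\to Z$ is a $\mu$-directed colimit of such pushouts, and by Fact \ref{pure}(1) its relation is the intersection of theirs. So every corelation is a $\mu$-directed join of basic ones, and $L(N)$ is a set. For the same reason, any pair $N\rightrightarrows Z$ whose relation is reflexive defines an element of $L(N)$.
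\end{remark}

\begin{hyp}\label{hyp}
Until Theorem \ref{main}, we assume that $\ck$ does not have many objects.
\end{hyp}

\begin{lem}\label{difun}
Given a cospan $A\to Y\leftarrow B$ and morphisms $a:A\to W$, $b:B\to W$, write $R(a,b)$ if $(a,b)$ extends to $Y$. Then $R$ is difunctional: $R(a,b)$, $R(a',b)$ and $R(a',b')$ imply $R(a,b')$.
\end{lem}
\begin{proof}
Suppose that $a,a',b,b'$ form a counterexample. For a linear order $J$, let $G(J)$ be freely generated by morphisms $a_i:A\to G(J)$ and $b_i:B\to G(J)$, for $i\in J$, and by a copy of $Y$ extending $(a_i,b_j)$ for each $i<j$. Fix $i$. Send $a_k$ to $a$ if $k\ge i$, and to $a'$ otherwise. Send $b_l$ to $b'$ if $l\le i$, and to $b$ otherwise. This extends to a morphism $G(J)\to W$, so $R(a_i,b_j)$ fails for $j\le i$. By Lemma \ref{order}, applied to $s_i=(a_i,b_i)$, there are many objects.
\end{proof}

\begin{prop}\label{modular}
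Each $\sim_X$ is an equivalence relation, and $L(N)$ is a complete modular lattice. Moreover:
\begin{enumerate}
\item $f\sim_{X\wedge Y}g$ if and only if there is $h$, into a pure extension, with $f\sim_Xh\sim_Yg$.
\item If $f\sim_Xg$, then $f_*X=g_*X$.
\end{enumerate}
\end{prop}
\begin{proof}
A reflexive difunctional relation is an equivalence relation. The relation in (1) is given by a corelation, the pushout of $X$ and $Y$ over $N$. It is therefore the least equivalence relation containing $\sim_X$ and $\sim_Y$, which proves (1). For modularity, let $X\le X'$, and suppose that $f\sim_Xg$ and $f\sim_Yh\sim_{X'}g$. Then $h\sim_Xf$, so $f$ and $g$ agree on $(X\vee Y)\wedge X'$. For (2), note that $kf\sim_Xkg$ for every $k$.
\end{proof}

Two consequences will be used constantly. If $e$ is the identity on $X$, then $e_*X=X$. In a pushout $M_1\sqcup_PM_2$ we have $M_1\wedge M_2=P$, since morphisms agreeing on $P$ can be glued.

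\begin{notation}\label{ladder}
Let $\kappa$ be an infinite regular cardinal, let $\lambda$ be $\nu$-closed for a large $\nu\ge\kappa$, and let $E=\{\delta<\lambda:\cf\delta=\kappa\}$. For $\delta\in E$, choose an increasing cofinal $\eta_\delta:\kappa\to\delta$. Given a stationary $S\subseteq E$ and $\delta\le\lambda$, put
$$T_\delta=\bigcup_{\alpha<\delta}{}^{<\kappa}\alpha\ \cup\ \{\eta_\alpha:\alpha\in S\cap\delta\}.$$
Let $d(t,t')$ be the length of the longest common initial segment of $t$ and $t'$. For $\delta\in E\setminus S$, the longest initial segment $t^\delta$ of $t\in T_\lambda$ with values below $\delta$ lies in $T_\delta$. Either $t^\delta=(t')^\delta$, or $d(t^\delta,(t')^\delta)=d(t,t')$.

We will build smooth chains $(A_\delta)_{\delta<\lambda}$ of $\lambda$-presentable objects, with colimit $A$. By the usual back-and-forth argument, an isomorphism between two such colimits induces isomorphisms between the $\delta$-th terms for a club of $\delta$, and interleaves the chains below $\delta$. There are $2^\lambda$ stationary subsets of $E$ that are distinct modulo clubs. So if $S$ can be read off from the chain modulo clubs, then $\ck$ has many objects. These objects have size exactly $\lambda$, as one sees by comparing with a constant chain.
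\end{notation}

\begin{lem}[Completeness]\label{complete}
Let $\kappa$ be an infinite regular cardinal, let $X_\xi$ be corelations on $N$, and let $h_\xi:N\to W$, for $\xi<\kappa$. Suppose that $h_\xi\sim_{X_\xi}h_\zeta$, with a witness in $W$, whenever $\xi<\zeta$. Then there is $h:N\to W$ with $h\sim_{X_\xi}h_\xi$ for all $\xi$.
\end{lem}
\begin{proof}
Suppose not. Let $A_\delta$ be freely generated by morphisms $c_t:N\to A_\delta$, for $t\in T_\delta$, and by a witness of $c_t\sim_{X_{d(t,t')}}c_{t'}$ for each pair $t\ne t'$. If $\delta\in E\setminus S$, then $c_t\mapsto c_{t^\delta}$ gives a retraction of $A_\delta\to A$.

Now let $\delta\in S$ and $\eta=\eta_\delta$. The assignment $c_t\mapsto h_{d(t,\eta)}$ extends to a morphism $A_\delta\to W$. Indeed, if $d(t,\eta)<d(t',\eta)$, then $d(t,t')=d(t,\eta)$, and witnesses exist in both directions by Lemma \ref{difun}. If $A_\delta\to A$ had a retraction, the composite
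$$N\xrightarrow{c_\eta}A\to A_\delta\to W$$
would be an $h$ as required. Thus $S$ is the set of $\delta\in E$ at which $A_\delta\to A$ does not split, contradicting Hypothesis \ref{hyp}.
\end{proof}

Call $C\in L(N)$ \emph{compact} if $C\le[a]$ for some $a:A\to N$ with $A\in\ck_\mu$. A family is \emph{independent over $P$} if each member meets the join of $P$ and the other members in $P$.

\begin{prop}\label{chains} \
\begin{enumerate}
\item $L(N)$ is upper continuous: meets distribute over directed joins.
\item If $(X_i)$ is independent over $P$, and the morphisms $f_i:N\to W$ agree on $P$, then there is $f$, into a pure extension, with $f\sim_{X_i}f_i$ for all $i$.
\item There is no strictly increasing chain of length $\mu$ below a compact element.
\end{enumerate}
\end{prop}
\begin{proof}
(1) It suffices to treat a chain $(X_\xi)$ of regular length. Suppose that $f$ and $g$ agree on each $C\wedge X_\xi$. Choose $h_\xi$ with $f\sim_Ch_\xi\sim_{X_\xi}g$. Put all the $h_\xi$, and all the necessary witnesses, in one pure extension. Lemma \ref{complete}, applied to $(C\vee X_\xi)$, gives $h$ with $f\sim_Ch\sim_{\bigvee X_\xi}g$.

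(2) We use induction on the size of the family. The finite case is Proposition \ref{modular}(1). An infinite family is the union of a chain, of regular length, of smaller ones. Choose a solution for each of these separately, and apply Lemma \ref{complete}.

(3) Let $(X_\xi)_{\xi<\mu}$ be increasing and below $[a]$, with $A\in\ck_\mu$. Let $W$ be freely generated by morphisms $c_\xi:N\to W$ and by witnesses of $c_\xi\sim_{X_\xi}c_\zeta$ for $\xi<\zeta$. Take $h:N\to W$ with $h\sim_{X_\xi}c_\xi$ for all $\xi$. Then $ha$ factors through the object $W_0$ generated by the data with indices at most $\xi_0$, for some $\xi_0<\mu$.

Suppose that $f\sim_{X_{\xi_0}}g$. There are morphisms $k,k'$ out of $W$ that coincide on $W_0$, such that $kc_\xi=f$ for all $\xi$, and $k'c_\xi=g$ for $\xi>\xi_0$. Since $kha=k'ha$, for $\xi>\xi_0$ we get
$$f\sim_{X_\xi}kh\sim_{X_\xi}k'h\sim_{X_\xi}g.$$
Hence $X_\xi=X_{\xi_0}$.
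\end{proof}

\begin{lem}\label{continuity} \
\begin{enumerate}
\item The compact elements are the basic ones. A compact element below a $\mu$-directed join is below one of its terms.
\item Let $N=\colim N_j$ be $\mu$-directed. Every compact element of $L(N)$ is the image of a compact element of some $L(N_j)$. If $C,X\in L(N_j)$, with $C$ compact, and their images satisfy $C\le X$ in $L(N)$, then they do so at some later stage.
\item If $m:M\to N$ is pure, then $m_*$ is an isomorphism from $L(M)$ onto the set of elements below $[m]$. A morphism $a$ factors through $m$ if and only if $[a]\le[m]$.
\end{enumerate}
\end{lem}
\begin{proof}
Compact elements are basic by Remark \ref{basic} and Proposition \ref{chains}(3). A basic corelation, together with its retraction, is given by morphisms out of $\mu$-presentable objects, so it descends along $\mu$-directed colimits. For basic $C$, the inequality $C\le X$ says that the pair $N\rightrightarrows Z$ defining $X$ has a $C$-witness in $Z$. This also descends along $\mu$-directed colimits, which proves (1) and (2).

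If $m$ has a retraction $r$, then $r_*$ is inverse to $m_*$, by Proposition \ref{modular}(2). The general case of (3) follows from (2) and Fact \ref{pure}(1). The last assertion holds because $m$ is the equalizer of its cokernel pair.
\end{proof}

From now on, we identify the lattice of a pure subobject with its image in $L(N)$.

\section{Summands}\label{summand-sec}

In an interval $[P,X]$ we regard $P$ as zero. A \emph{direct decomposition} is an independent family with join $X$, and a \emph{summand} is a member of one. An element $C$ is \emph{essential} in $E\ge C$ if no nonzero element below $E$ is disjoint from $C$. A \emph{closure} of $C$ is a maximal essential extension of $C$, and $C$ is \emph{closed} if it is its own closure. When we speak of isomorphisms or summands of an element $E$, we mean those of $[P,E]$.

The following facts hold in any upper continuous modular lattice. Closures and maximal disjoint elements exist, and summands are closed. Independence has finite character, and is preserved when the members are replaced by essential extensions. If $X_1$ is closed and $X_2$ is maximal disjoint from $X_1$, then $X_1$ is maximal disjoint from $X_2$.

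For any morphism $P\to N$, write $L(N/P)$ for the interval $[P,1]$ of $L(N)$.

\begin{remark}\label{split}
The two coprojections into $N\sqcup_PN$ are split, with meet $P$ and join $1$. By modularity, $L(N/P)\cong L(N\sqcup_PN/N)$. So in statements about the lattice $L(N/P)$, we may assume that $P\to N$ has a retraction $r$.

In that case, every summand $X$ is given by a retract of $N$. Indeed, let $X'$ be a complement. Choose $e$ agreeing with the identity on $X$ and with $r$ on $X'$. Then $[e]=X$. By Lemma \ref{continuity}(3), $e$ is an endomorphism of $N$, and it is idempotent.
\end{remark}

In the next lemma and in Proposition \ref{two}, $P\to N$ has a retraction $r$, and each of $N_1,N_2\in L(N/P)$ is maximal disjoint from the other.

\begin{lem}\label{grid}
There are objects $G_1,G_2$ under $P$, and a pure morphism $N\to G_1\sqcup_PG_2$ under $P$, such that $N_1\le G_1$ and $N_2\le G_2$.
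\end{lem}
\begin{proof}
For a linear order $J$, let $G(J)$ be freely generated under $P$ by:
\begin{itemize}
\item morphisms $a_i,b_i:N\to G(J)$, for $i\in J$;
\item for $i<j$, a morphism $c_{ij}:N\to G(J)$, with witnesses of $c_{ij}\sim_{N_1}a_i$ and $c_{ij}\sim_{N_2}b_j$.
\end{itemize}
Since $N_1\wedge N_2=P$, any choice of images for $a_i$ and $b_j$ under $P$ can be completed, in a pure extension, by an image for $c_{ij}$ and its witnesses. Sending the new $a_i$ and $b_j$ to $r$, we see that $G(J')\to G(J)$ is pure for $J'\subseteq J$. Sending all generators to the identity, we see that each $c_{ij}$ splits.

Let $\Phi((a,b),(a',b'))$ say that there is a pure $k$ with $k\sim_{N_1}a$ and $k\sim_{N_2}b'$. This holds of $(a_i,b_i)$ and $(a_j,b_j)$ when $i<j$. By Lemma \ref{order} and Hypothesis \ref{hyp}, it also holds for some $J$ and some $i\ge j$. Fix these, let $k:N\to G=G(J)$ be the resulting morphism, and regard $N$ as a pure subobject through $k$.

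There is no generator $c_{ij}$. Hence $G=G_1'\sqcup_{G_0}G_2'$, where $G_1'$ omits the generators involving $b_j$, $G_2'$ omits those involving $a_i$, and $G_0$ omits both. By the freedom in choosing images noted above, $[a_i]\wedge G_2'=P$ and $[b_j]\wedge G_1'=P$. So $N\wedge G_1'$ contains $N_1$ and is disjoint from $N_2$, and therefore equals $N_1$. It follows that $N\wedge G_0\le N_1\wedge G_2'=P$.

Let $\rho:G\to P$ send all generators to $r$. There is a morphism from $G$ to a pure extension of $G$ that agrees with the identity on $N$ and with $\rho$ on $G_0$. Put $G_l=G_l'\sqcup_{G_0}P$, where the pushout is along $\rho$. The morphism just found factors through $G_1\sqcup_PG_2$, so $N\to G_1\sqcup_PG_2$ is pure.
\end{proof}

A pure morphism need not have a retraction. The next lemma supplies a substitute on those compact elements which behave like points of a torsor. Think of $d$ as the difference of two such points.

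\begin{lem}\label{torsor}
Let $P\to N$ be a morphism and let $N\to G$ be pure. Let $u,v:G\to G\sqcup_NG$ be the coprojections, and $\nabla$ the codiagonal. Suppose that $m\in L(G)$ and $d\in L(G\sqcup_NG)$ are compact, with
$$\nabla_*d\le P\qquad\text{and}\qquad v_*m\le[u]\vee d.$$
Then there are a pure extension $N\to N^*$ and a morphism $w:G\to N^*$ under $N$ with $w_*m\le N$.
\end{lem}
\begin{proof}
Write $G=\colim G_j$ under $N$, as in Fact \ref{pure}(1). By Lemma \ref{continuity}, for some $j$ the elements $m$ and $d$ come from $G_j$ and $G_j\sqcup_NG_j$, and satisfy both inequalities there.

Say that $f,g:G_j\to W$ are related if they coincide on $N$ and there are $w_1,w_2$, from $G$ to a pure extension of $W$, which extend this common restriction and satisfy $(f,g)\sim_d(w_1,w_2)$. This relation is given by a pair of morphisms out of $G_j$. It is reflexive, since $N\to G$ is pure and $\nabla_*d\le P$. So it defines some $K\ge N$ in $L(G_j)$.

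The top element of $L(G_j)$ is the join of $N$ and a compact element. By modularity, so is $K$. Two morphisms out of $G$ that coincide on $N$ have related restrictions to $G_j$, so the image of $K$ in $L(G)$ is $N$. By Lemma \ref{continuity}(2), the same is true in some $L(G_{j'})$.

Let $\sigma:G_{j'}\to N$ be a retraction. The canonical morphism $\iota:G_{j'}\to G$ coincides with $\sigma$ on $N$. Hence their restrictions to $G_j$ are related, say $(\iota,\sigma)\sim_d(w_1,w_2)$. In $L(G\sqcup_NG)$ we have
$$d\wedge[u]\le u_*\nabla_*d\le P.$$
So there is a morphism $(\id,w)$, from $G\sqcup_NG$ to a pure extension $N^*$ of $G$, with $(\id,w)\sim_d(w_1,w_2)$. On $G_j\sqcup_NG_j$, the morphisms $(\iota,w)$ and $(\iota,\sigma)$ agree on $[u]\vee d$, hence on $v_*m$. Therefore $w_*m=\sigma_*m\le N$.
\end{proof}

\begin{prop}\label{two}
$N_1\vee N_2=1$.
\end{prop}
\begin{proof}
Embed $N$ in $G=G_1\sqcup_PG_2$ by Lemma \ref{grid}. By maximality, $N\wedge G_l=N_l$. Put
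$$M_1=(N\vee G_2)\wedge G_1,\qquad M_2=(N\vee G_1)\wedge G_2.$$
By modularity, each of $M_1\vee M_2$, $N\vee M_1$ and $N\vee M_2$ equals $(N\vee G_1)\wedge(N\vee G_2)$. The isomorphisms
$$[P,M_1]\cong[G_2,N\vee G_2]\cong[N_2,N]$$
send $N_1$ to $N_1\vee N_2$. The latter is essential in $[N_2,N]$, by maximality of $N_2$. So $N_1$ is essential in $[P,M_1]$. Likewise, $N_2$ is essential in $[P,M_2]$.

With $u$, $v$ and $\nabla$ as in Lemma \ref{torsor}, put
$$D=(u_*M_1\vee v_*M_1)\wedge(u_*M_2\vee v_*M_2).$$
Then $\nabla_*D\le M_1\wedge M_2=P$. Also $v_*M_1\le N\vee v_*M_2\le u_*M_1\vee u_*M_2\vee v_*M_2$. By modularity and symmetry,
\begin{equation}\label{difference}
v_*M_l\le u_*M_l\vee D\qquad(l=1,2).
\end{equation}

We claim that if $N\to N^*$ is pure and $w:G\to N^*$ is a morphism under $N$, then $C=w_*M_1\wedge N_2$ equals $P$. Work in $G^*=G\sqcup_NN^*$, in which $G$ and $N^*$ are pure. Let $\hat w:G^*\to N^*$ be the retraction induced by $w$. Let $D'$ be the image of $D$ under $(\id,w):G\sqcup_NG\to G^*$. Then $\hat w_*D'=w_*\nabla_*D\le P$. By \eqref{difference}, $C\le M_1\vee D'$. So
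$$C\vee D'=C_1\vee D',\qquad\text{where }C_1=(C\vee D')\wedge M_1.$$
Now $\hat w$ fixes $C_1\wedge N_1$ and sends $C_1$ into $C$. Hence $C_1\wedge N_1\le C\wedge N_1=P$. Since $N_1$ is essential in $M_1$, we get $C_1=P$. Thus $C\le D'$, and $C=\hat w_*C\le P$. This proves the claim. Symmetrically, $w_*M_2\wedge N_1=P$.

Let $y\le N$ be compact, and choose compact $m_l\le M_l$ with $y\le m_1\vee m_2$. By \eqref{difference}, Lemma \ref{torsor} applies to $m=m_1\vee m_2$ and a suitable compact $d\le D$. It gives $w$ with $w_*m\le N$. By the claim, $N_1\vee w_*m_1$ is an element of $L(N)$ disjoint from $N_2$, so $w_*m_1\le N_1$. Similarly $w_*m_2\le N_2$. Hence $y=w_*y\le N_1\vee N_2$.
\end{proof}

Infinite joins require a form of local character.

\begin{lem}\label{local}
Let $(H_\xi)_{\xi<\kappa}$ be an increasing chain of retracts of $N$, with join $H<1$ in $L(N)$. Then there are $C\not\le H$ and $\xi<\kappa$ with $C\wedge H\le H_\xi$.
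\end{lem}
\begin{proof}
We may assume that $\kappa$ is infinite and regular. Let $r_\xi$ be an idempotent of $N$ with image $H_\xi$. Using Notation \ref{ladder}, let $A_\delta$ be freely generated by morphisms $c_t:N\to A_\delta$, for $t\in T_\delta$, subject to $c_t$ and $c_{t'}$ coinciding on $H_{d(t,t')}$. Call $\delta\in E$ \emph{good} if for every $Y>A_\delta$ in $L(A)$ there are $Y'\le Y$ and $\alpha<\delta$ with
$$Y'\not\le A_\delta\qquad\text{and}\qquad Y'\wedge A_\delta\le A_\alpha.$$

Every $\delta\in E\setminus S$ is good. Indeed, by upper continuity and modularity, there is a finite $F\subseteq T_\lambda$ such that $Y'=Y\wedge\bigvee_{t\in F}[c_t]$ is not below $A_\delta$. The retraction $c_t\mapsto c_{t^\delta}$ sends $Y'$ into some $A_\alpha$ with $\alpha<\delta$, and it fixes $Y'\wedge A_\delta$.

The set of good $\delta$ is an invariant of $A$ modulo clubs. So, by Hypothesis \ref{hyp}, there is a choice of $\lambda$ and $S$ for which some $\delta\in S$ is good. Let $\eta=\eta_\delta$. Define $\pi:A\to N$ by $\pi c_\eta=\id$ and $\pi c_t=r_{d(t,\eta)}$ for $t\ne\eta$. Then $\pi_*A_\delta\le H$, so $Y=A_\delta\vee[c_\eta]$ is strictly above $A_\delta$. Take $Y'$ and $\alpha$ as above, and put $C=\pi_*Y'$.

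By modularity, $Y'\vee A_\delta=A_\delta\vee(c_\eta)_*C_1$ for some $C_1\in L(N)$. Since $(c_\eta)_*H\le A_\delta$, we have $C_1\not\le H$. Applying $\pi_*$ gives $C_1\le C\vee H$, so $C\not\le H$.

Choose $\xi$ with $\eta(\xi)\ge\alpha$. Then $\pi$ and $r_\xi\pi$ agree on $A_\alpha$. So there is $h$ with $\pi\sim_{A_\delta}h\sim_{Y'}r_\xi\pi$. Put $e=hc_\eta$. This is the identity on each $H_\zeta$. Hence $h$ and $e\pi$ agree on $A_\delta$ and on $[c_\eta]$, and so on $Y'$. We obtain $\id\sim_He\sim_Cr_\xi$. Therefore $C\wedge H=(r_\xi)_*(C\wedge H)\le H_\xi$.
\end{proof}

\begin{thm}\label{summands}
For every morphism $P\to N$, the following hold in $L(N/P)$.
\begin{enumerate}
\item Every closed element is a summand, and any element maximal disjoint from it is a complement. Any two closures of an element are isomorphic.
\item The join of an independent family of summands is a summand.
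\item If $(X_i)$ is a direct decomposition and $E$ is a nonzero summand, then some nonzero summand of $E$ is isomorphic to a summand of some $X_i$.
\end{enumerate}
\end{thm}
\begin{proof}
By Remark \ref{split}, we may assume that $P\to N$ splits. Summands are then retracts.

(1) The first assertion is Proposition \ref{two}. An element maximal disjoint from $C$ is thus a common complement of all closures of $C$, which gives the second.

(2) Let $X_1$ and $X_2$ be disjoint summands. Extend $X_2$ to a complement $X'$ of $X_1$. By (1), $X_2$ is a summand of $X'$, so $X_1\vee X_2$ is a summand. In general, well-order the family and argue by induction. At a limit stage we have a chain of summands $H_\xi$, with join $H$. Let $\bar H$ be a closure of $H$. If $H<\bar H$, apply Lemma \ref{local} inside $\bar H$ to get $C$ and $\xi$. Then $(C\vee H_\xi)\wedge H=H_\xi$, and $H$ is essential in $\bar H$. So $C\vee H_\xi$ is a proper essential extension of $H_\xi$, which is impossible.

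(3) Let $F$ be a minimal finite set such that $C=E\wedge\bigvee_{j\in F}X_j$ is nonzero. Take $i\in F$, and put $X'=\bigvee_{j\ne i}X_j$. A closure $E_1$ of $C$ in $E$ is disjoint from $X'$. By (2), $E_1\vee X'$ is a summand, hence a summand of $[X',1]\cong[P,X_i]$. Finally, $[X',E_1\vee X']\cong[P,E_1]$.
\end{proof}

Over a pure subobject, decompositions of the lattice are decompositions of the object.

\begin{prop}\label{pushout}
Let $P\to N$ be pure, and let $(X_i)$ be a direct decomposition of $L(N/P)$. Then each $X_i$ is given by a pure subobject $N_i$, and $N=\coprod_PN_i$.
\end{prop}
\begin{proof}
Let $X$ be a summand, with complement $X'$. Let $N_X$ be the equalizer of a corelation representing $X$. Thus $a$ factors through $N_X$ if and only if $[a]\le X$.

We claim that if $A\in\ck_\mu$, $a:A\to N$, $C\in L(A)$ and $a_*C\le X$, then there is $b:A\to N$ with $[b]\le X$ and $b\sim_Ca$. Let $u,v:N\to N'=N\sqcup_PN$ be the coprojections, and choose $h$ with $v\sim_Xh\sim_{X'}u$. Then $[h]\le[u]\vee v_*X$, so $h$ factors through $N'$. Moreover, $ha\sim_Cva$. Write $N=\colim P_j$ with each $P\to P_j$ split, so that $N'=\colim(P_j\sqcup_PN)$. By Lemma \ref{continuity}, $ha$ comes from some $a':A\to P_j\sqcup_PN$ with $[a']\le P_j\vee v_*X$ and $a'\sim_Cva$. Composing $a'$ with the retraction onto $N$ that sends $P_j$ to $P$ gives $b$.

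Every compact element below $X$ has the form $a_*C$, and then equals $b_*C\le[b]$. Hence $N_X$ represents $X$. Taking $C=[x]$ for a morphism $x:A_0\to A$ of $\ck_\mu$ shows that $N_X\to N$ is pure.

The comparison $k:\tilde N=\coprod_PN_i\to N$ is an epimorphism, since $[k]=1$. As $N_i\to N$ is pure, the coprojection $N_i\to\tilde N$ extends to a morphism $f_i$ from $N$ to a pure extension of $\tilde N$. Proposition \ref{chains}(2) gives $f$ with $f\sim_{X_i}f_i$ for all $i$. Then $fk$ is pure, so $k$ is pure, and therefore an isomorphism.
\end{proof}

\begin{remark}
The last argument also shows that two pure subobjects $M_1,M_2\supseteq P$ are disjoint in $L(N/P)$ if and only if $M_1\sqcup_PM_2\to N$ is pure. So disjointness extends the independence relation that \cite{lrv23} associates with pure monomorphisms.
\end{remark}

\section{Trees and the main gap}\label{tree-sec}

By Hypothesis \ref{hyp}, we can fix a $\nu_0$-closed $\lambda$ with $I(\lambda,\ck)<2^\lambda$. Call an object \emph{small} if it is $\lambda$-presentable. Call an interval \emph{small} if it has no strictly increasing chain of length $\lambda$. By Proposition \ref{chains}, $[P,Q]$ is small if and only if $Q$ is the join of $P$ and fewer than $\lambda$ compact elements. If $P$ is a small pure subobject, such a $Q$ lies below a small pure subobject.

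\begin{defin}
A \emph{tree} in $\ck$ is a diagram $(Q_t)$ of small objects and pure morphisms, indexed by a rooted tree with no infinite branch. The \emph{rank} of a node is the least ordinal above the ranks of its children. The rank of the tree is that of its root.
\end{defin}

Let $N$ be the colimit of a tree. For a subtree $J$, by which we mean a nonempty downward closed set of nodes, let $Q_J$ be the colimit over $J$. Let $N_t$ be the colimit over the nodes comparable with $t$, and let $t^-$ be the parent of $t$. Then $N$ is the wide pushout under $Q_J$ of the objects $Q_J\sqcup_{Q_{t^-}}N_t$, where $t$ ranges over the minimal nodes outside $J$. By induction on rank, every $Q_J\to N$ is pure. Hence
\begin{equation}\label{cones}
L(N/Q_J)\text{ has a direct decomposition into copies of these }L(N_t/Q_{t^-}).
\end{equation}

Ranks of trees are not invariants of their colimits. The following notion depends only on the lattice.

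\begin{defin}
By induction on $\beta$, a nontrivial interval $[P,X]$ is \emph{$\beta$-thick} if the following holds for every nonzero summand $E$ and every $\beta'<\beta$. There is $Q\in[P,E]$, with $[P,Q]$ small, such that some direct decomposition of $[Q,E]$ has at least $\lambda$ members that are $\beta'$-thick.
\end{defin}

\begin{remark}\label{persist}
A $\beta$-thick interval is $\beta'$-thick for $\beta'\le\beta$, and its nonzero summands are $\beta$-thick. Let $E$ and $Q$ be as in the definition, with thick members $F_k$. Extend the decomposition to one of $[Q,X]$, and let $Q'\ge Q$ be small over $P$. Then $Q'$ lies below the join of fewer than $\lambda$ members. For the remaining $k$, the elements $Q'\vee F_k$ are part of a direct decomposition of $[Q',X]$, and they are isomorphic to the $F_k$.
\end{remark}

\begin{lem}\label{upper}
If $N$ is the colimit of a tree of rank at most $\beta$, with root $P$, then $L(N/P)$ has no $\beta$-thick summand.
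\end{lem}
\begin{proof}
We use induction on $\beta$; the case $\beta=0$ is trivial. Suppose there is such a summand. By \eqref{cones} and Theorem \ref{summands}(3), there is one in $L(N_t/P)$ for some child $t$ of the root. Let $\beta'<\beta$ be the rank of $t$. By Remark \ref{persist}, $L(N_t/Q_J)$ has a $\beta'$-thick summand for some subtree $J\ni t$. By \eqref{cones} and Theorem \ref{summands}(3) again, so does $L(N_s/Q_{s^-})$ for some $s>t$. But $N_s$ is the colimit of a tree of rank at most $\beta'$ with root $Q_{s^-}$, contradicting the induction hypothesis.
\end{proof}

\begin{lem}\label{fodor}
Let $P\to E$ be pure, with $P$ small. Suppose that $L(E/Q)$ has a $\beta$-thick summand for every small pure subobject $Q\supseteq P$. Then, for some such $Q$, a direct decomposition of $L(E/Q)$ has $\lambda$ members that are $\beta$-thick.
\end{lem}
\begin{proof}
Build a continuous increasing chain $(Q_\xi)_{\xi<\lambda}$ in $L(E/P)$ whose successor terms are small pure subobjects. If $\cf\xi=\mu$, then $Q_\xi$ is also a small pure subobject. For such $\xi$, choose a $\beta$-thick summand $F_\xi$ of $L(E/Q_\xi)$ and a compact $c_\xi\le F_\xi$ not below $Q_\xi$. Arrange that $c_\xi\le Q_{\xi+1}$.

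Each $c_\xi\wedge Q_\xi$ is compact. By Fodor's lemma, there is a successor term $Q$ such that $c_\xi\wedge Q_\xi\le Q\le Q_\xi$ for $\lambda$ many $\xi$. For these $\xi$, the elements $c_\xi\vee Q$ are independent over $Q$. Their closures $F_\xi'$ in $L(E/Q)$ are thus part of a direct decomposition.

Since $F_\xi'$ is disjoint from $Q_\xi$, it has a complement above $Q_\xi$. So $F_\xi'\vee Q_\xi$ is a summand of $L(E/Q_\xi)$ isomorphic to $F_\xi'$, and it is a closure of $c_\xi\vee Q_\xi$. Another closure of this element is a summand of $F_\xi$. By Theorem \ref{summands}(1), $F_\xi'$ is $\beta$-thick.
\end{proof}

\begin{prop}\label{structure}
Let $P\to N$ be pure, with $P$ small. If $L(N/P)$ has no $\beta$-thick summand, then $N$ is the colimit of a tree of rank at most $\beta$ with root $P$.
\end{prop}
\begin{proof}
We use induction on $\beta$. By Proposition \ref{pushout}, summands are pure subobjects. Call a nonzero summand $E$ \emph{reducible} if, for some $\beta'<\beta$ and some small pure subobject $Q\supseteq P$ of $E$, the interval $L(E/Q)$ has no $\beta'$-thick summand. No nonzero summand is $\beta$-thick, so by Lemma \ref{fodor} each contains a reducible one.

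Take a maximal independent family $(E_i)$ of reducible summands. Its join is a summand, by Theorem \ref{summands}(2), and by maximality its complement is zero. Hence $N=\coprod_PE_i$. By induction, each $E_i$ is the colimit of a tree of rank less than $\beta$ whose root contains $P$. Attach these trees to $P$.
\end{proof}

It remains to bound thickness. We first cut a thick object down to an exact value.

\begin{lem}\label{truncate}
Let $\beta<\lambda$. Let $P\to Y$ be pure, with $P$ small and $L(Y/P)$ $(\beta+1)$-thick. Then $Y$ has a pure subobject $X\supseteq P$ such that $L(X/P)$ is $\beta$-thick, and $X$ is the colimit of a tree with root $P$, of rank at most $\beta+1$, having at most $\lambda$ nodes.
\end{lem}
\begin{proof}
We use induction on $\beta$. Passing to a summand, we may assume that $c\vee P$ is essential in $Y$ for some compact $c$. There are fewer than $\lambda$ elements $C\le c$, since they are basic corelations on one small pure subobject. For each such $C\not\le P$, let $E_C$ be a closure of $C\vee P$. By Remark \ref{persist}, there is a small pure subobject $Q\ge c\vee P$ such that, for every $C$, the interval $L(Y/Q)$ has $\lambda$ independent $\beta$-thick summands below $Q\vee E_C$.

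List the pairs $(C,\beta')$ with $\beta'<\beta$ as $(C_\xi,\beta_\xi)_{\xi<\lambda}$, each occurring $\lambda$ times. (If $\beta=0$, simply take $X=Q$.) We choose compact elements $c_\xi$ recursively. The join of $Q$ and the earlier $c_\zeta$ is small over $Q$, so it is disjoint from one of the thick summands below $Q\vee E_{C_\xi}$. Inside that summand, choose a compact $c_\xi\not\le Q$ and a closure $F_\xi$ of $c_\xi\vee Q$.

The $F_\xi$ are independent $\beta$-thick summands of $L(Y/Q)$. The induction hypothesis, applied to $Q\to F_\xi$ and $\beta_\xi$, gives $X_\xi\subseteq F_\xi$. Put $X=\coprod_QX_\xi$. By Theorem \ref{summands}(2) and Proposition \ref{pushout}, this is a pure subobject of $Y$. It is the colimit of a tree of the required form, in which $Q$ is the only child of $P$.

Let $E$ be a nonzero summand of $L(X/P)$, and let $\beta'<\beta$. Then $C=E\wedge c$ is not below $P$. Let $\bar E$ be a closure of $X\wedge E_C$ in $L(X/P)$. It is a closure of $C\vee P$, so it is isomorphic to a summand of $E$. It therefore suffices to check the condition for $\bar E$. If $(C_\xi,\beta_\xi)=(C,\beta')$, then
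$$X_\xi=Q\vee(X_\xi\wedge E_C)\le Q\vee\bar E.$$
These $\lambda$ elements are $\beta'$-thick, and they are part of a direct decomposition of $[Q,Q\vee\bar E]\cong[Q\wedge\bar E,\bar E]$. Since $[P,Q\wedge\bar E]$ is small, we are done.
\end{proof}

\begin{prop}\label{shallow}
If $P\to N$ is pure and $P$ is small, then $L(N/P)$ has no $\lambda$-thick summand.
\end{prop}
\begin{proof}
Suppose it does. For each $\beta<\lambda$, Lemmas \ref{truncate} and \ref{upper} give $X_\beta\supseteq P$ such that $L(X_\beta/P)$ is $\beta$-thick and has no $(\beta+1)$-thick summand. For unbounded $S\subseteq\lambda$, let $N_S$ be the wide pushout under $P$ of the $X_\beta$ with $\beta\in S$. It has size $\lambda$, and it is the colimit of the union of the corresponding trees.

For an interval, let $\Sigma$ be the set of $\beta$ such that some $\beta$-thick summand has no $(\beta+1)$-thick summand. Let $J$ be a subtree with fewer than $\lambda$ nodes. Outside the root, $J$ meets the tree of $X_\beta$ only for a bounded set of $\beta$. By \eqref{cones}, Lemma \ref{upper} and Theorem \ref{summands}(3), the set $\Sigma(L(N_S/Q_J))$ agrees with $S$ outside a bounded subset of $\lambda$.

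Given an isomorphism $f:N_S\to N_{S'}$, going back and forth $\omega$ times yields subtrees $J$ and $J'$, of size less than $\lambda$, with $f_*Q_J=Q_{J'}$ in $L(N_{S'})$. So $S$ and $S'$ have bounded symmetric difference. There are $2^\lambda$ unbounded subsets of $\lambda$ whose pairwise symmetric differences are unbounded. This contradicts $I(\lambda,\ck)<2^\lambda$.
\end{proof}

We now drop Hypothesis \ref{hyp}.

\begin{thm}[Main theorem]\label{main}
Let $\ck$ be a locally $\mu$-presentable category. At least one of the following holds.
\begin{enumerate}
\item There is an infinite $\nu$ such that $I(\lambda,\ck)=2^\lambda$ for every $\nu$-closed $\lambda$.
\item There is a regular $\lambda$ such that every object of $\ck$ is the colimit of a tree of $\lambda$-presentable objects and $\mu$-pure monomorphisms, of rank at most $\lambda$.
\end{enumerate}
In the second case, there is an ordinal $\gamma$ such that, for all $\alpha$,
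$$I(\aleph_\alpha,\ck)\le\beth_\gamma(|\alpha|+\aleph_0).$$
\end{thm}
\begin{proof}
If (1) fails, then Hypothesis \ref{hyp} holds. Every object has a small pure subobject, so (2) follows from Propositions \ref{shallow} and \ref{structure}.

Assume (2). Let $\nu\ge\lambda$ bound the number of morphisms in a skeleton of the $\lambda$-presentable objects. For $\aleph_\alpha<\lambda$, there are at most $\nu$ objects of size $\aleph_\alpha$. Let $N$ have size $\aleph_\alpha\ge\lambda$. It is the $\aleph_{\alpha+1}$-directed colimit of its subobjects $Q_J$ with $|J|\le\aleph_\alpha$, so it equals one of them. Thus $N$ is determined by a rooted tree of rank at most $\lambda$, with at most $\aleph_\alpha$ nodes, labelled from a set of size $\nu$.

Such a tree is determined by the label of its root and by the multiplicity of each isomorphism type among the trees above the children of the root. Each multiplicity has at most $|\alpha|+\aleph_0$ possible values. By induction on $\beta\le\lambda$, there are at most $\beth_{\beta+1}(|\alpha|+\nu)$ such trees of rank at most $\beta$. So we may take $\gamma$ to be the ordinal sum $\nu+\lambda+1$.
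\end{proof}

Under GCH, for example, the two cases exclude each other: compare them at $\aleph_{\beta+2}$, for a cardinal $\beta>\gamma+\nu$ with $\beta<\aleph_\beta$.

\begin{example} \
\begin{enumerate}
\item Sets fall under the second case, with trees of rank at most $1$. The category of functions $A\to B$ falls under it with trees of rank at most $2$. Over a small root, one attaches the points of $B$, each with a small part of its fibre, and then the remaining points of the fibres.
\item Several steps of the proof correspond to familiar sources of many objects. Graphs violate Lemma \ref{difun}, since adjacency is not difunctional. Abelian groups violate Lemma \ref{complete}, since $\mathbb{Z}$ is not $p$-adically complete. The category of maps $C\to A\times B$ with a chosen section violates Proposition \ref{two}, through the extra points lying over pairs.
\end{enumerate}
\end{example}

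\appendix

\section{Many objects from an order}

We adapt Shelah's argument for the order property. Nothing from Sections \ref{summand-sec} and \ref{tree-sec} is used, and Hypothesis \ref{hyp} is not assumed.

\begin{lem}\label{order}
Let $\theta\ge\mu$, and let $A$ be $\theta^+$-presentable. Let $\Phi$ assign to each object $W$ a binary relation on $\Hom(A,W)$, invariantly under isomorphisms. Let $G$ be a functor from linear orders and embeddings to $\ck$, with natural morphisms $s_i:A\to G(J)$ for $i\in J$. Assume that, for every $J$:
\begin{enumerate}
\item $G(J)$ is the colimit of the objects $G(J_0)$ with $J_0\subseteq J$ and $|J_0|\le\theta$, and these are $\theta^+$-presentable.
\item The morphisms $G(J_0)\to G(J)$ preserve $\Phi$, and every $\Phi$-related pair in $G(J)$ is the image of a $\Phi$-related pair in some such $G(J_0)$.
\item $\Phi(s_i,s_j)$ holds if and only if $i<j$.
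\end{enumerate}
Then $\ck$ has many objects.
\end{lem}
\begin{proof}
Write $f\prec g$ if $\Phi(f,g)$ holds and $\Phi(g,f)$ fails. Let $\nu\ge2^{\theta^+}$ bound the number of morphisms in a skeleton of the $\theta^+$-presentable objects, and let $\lambda$ be $\nu$-closed. For $S\subseteq\{\delta<\lambda:\cf\delta=\theta^+\}$, let
$$J_S=\sum_{\alpha\le\lambda}D_\alpha.$$
Here $D_\alpha$ is a $\theta^+$-saturated dense order without endpoints, of size at most $\nu$. Its coinitiality is $\theta^{++}$ if $\alpha\in S$, and $\theta^+$ otherwise. We use the same $D_\lambda$ for all $S$. Then $J_S$ is $\theta^+$-saturated. The object $G(J_S)$ has size $\lambda$ and receives exactly $\lambda$ morphisms from $A$.

Let $b:A\to G(J_S)$ factor through $G(J_0)$, with $|J_0|\le\theta$. By (2) and saturation, the relations $s_i\prec b$ and $b\prec s_i$ depend only on the cut of $i$ over $J_0$, for $i\notin J_0$. In particular:
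\begin{itemize}
\item[$(*)$] If $\delta\le\lambda$ has cofinality greater than $\theta$, these relations are constant for $i$ in some two-sided neighbourhood of the cut just below $D_\delta$.
\end{itemize}

Fix a coinitial set $C\subseteq D_\lambda$ of size $\theta^+$. Mark the data of $J_{S'}$ with primes. Suppose that $S\setminus S'$ is stationary, and that $f:G(J_S)\to G(J_{S'})$ is an isomorphism with $fs_i=s_i'$ for $i\in C$.

For $i$ below $D_\lambda$, we have $fs_i\prec s_j'$ for all $j\in C$. By $(*)$, this also holds for all sufficiently large $j$ below $D_\lambda$. Symmetrically, for each $j$ below $D_\lambda$, we have $s_j'\prec fs_i$ for all sufficiently large $i$ below $D_\lambda$. So there is $\delta\in S\setminus S'$ such that:
\begin{itemize}
\item $fs_i\prec s_j'$ whenever $i$ is below $D_\delta$ and $j\in D_\delta'$;
\item $s_j'\prec fs_i$ whenever $j$ is below $D_\delta'$ and $i\in D_\delta$.
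\end{itemize}

Let $C'\subseteq D_\delta'$ be coinitial, of size $\theta^+$. For each $j\in C'$, the first property and $(*)$ give $fs_i\prec s_j'$ for all sufficiently small $i\in D_\delta$. Since $D_\delta$ has coinitiality $\theta^{++}$, a single $i\in D_\delta$ works for all $j\in C'$. For this $i$, the second property and $(*)$ give $s_j'\prec fs_i$ for some $j\in C'$. This contradicts the asymmetry of $\prec$.

Letting $S$ range over $2^\lambda$ sets that are distinct modulo clubs, we obtain $2^\lambda$ objects that are pairwise nonisomorphic over $(s_i)_{i\in C}$. Each object admits at most $\lambda^{\theta^+}=\lambda$ such families of morphisms. Hence $I(\lambda,\ck)=2^\lambda$.
\end{proof}

\end{document}
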